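\documentclass[12pt]{amsart}
\usepackage{amssymb}

\title[A counterexample to F\"uredi's conjecture]{A counterexample to F\"uredi's conjecture on points in convex position}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{main}{Theorem}

\def\eps{\varepsilon}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\E{\mathbb E}
\def\sgn{\operatorname{sgn}}

\begin{document}

\begin{abstract}
Let $ES_d(n)$ be the least $N$ such that any $N$ points in general position in $d$-space include $n$ points in convex position. We prove that, for every $d\geq 3$ and all large $n$,
$$\log_2 ES_d(n)\geq c_d\, n^{1/(d-1)}(\log\log n)^{1/(2d-2)},$$
where $c_d>0$. This improves the lower bound of K\'arolyi and Valtr by an unbounded factor in the exponent, and it disproves F\"uredi's conjecture that $ES_3(n)=2^{O(\sqrt n)}$.
\end{abstract}

\maketitle

\section{Introduction}

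A finite set in $\R^d$ is in {\it general position} if any $d+1$ or fewer of its points are affinely independent. It is in {\it convex position} if none of its points lies in the convex hull of the others. Let $ES_d(n)$ denote the least $N$ such that every $N$-element set in general position in $\R^d$ has an $n$-element subset in convex position. Erd\H os and Szekeres [ES35], [ES61] showed that these numbers exist and that $ES_2(n)>2^{n-2}$. Suk [S17] proved that $ES_2(n)=2^{n+o(n)}$. (For sharper error terms, see [HMPT20], [HSS26].) For $d\geq3$, Pohoata and Zakharov [PZ22] obtained $ES_d(n)=2^{o(n)}$. In the other direction, K\'arolyi and Valtr [KV03] constructed $N$-element sets with only $O((\log N)^{d-1})$ points in convex position, so that
$$ES_d(n)\geq 2^{\Omega(n^{1/(d-1)})}.$$
F\"uredi conjectured that $ES_3(n)=2^{O(\sqrt n)}$, which would make this construction optimal in $3$-space, up to the constant in the exponent (see [M02, Section 3.1]).

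We show that the conjecture is false, and so is its analogue in every higher dimension.

\begin{main}
For every $d\geq3$ there is a $c_d>0$ such that, for all sufficiently large $n$, one can find at least
$$2^{\,c_d\, n^{1/(d-1)}(\log\log n)^{1/(2d-2)}}$$
points in general position in $\R^d$, no $n$ of which are in convex position.
\end{main}

Our construction shares a feature with the proof of Pach's theorem on multicolored simplices [P98]: well separated clusters behave like single points, so a point separated from them lies either in all simplices with one vertex in each cluster or in none. Pach extracts such clusters from a given set. We build them into the set, at many scales, in such a way that every large subset contains a point $O$ and meets $d+1$ clusters all of whose multicolored simplices contain $O$. This reduces the problem to a question about binary trees labelled by hyperplanes (Theorem 2.1). The doubling construction of [KV03] is essentially the case in which the label of a node depends only on its depth.

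The gain comes from letting a label depend on the path leading to it. We construct a tree of lines in the plane which has many leaves (Theorem 2.2), but no subtree of which cuts a typical member of a certain family of vertical lines into many pieces (Theorem 2.3). The first property is proved by a simple form of R\"odl's nibble [R85]. The second is enforced by a correlation score resembling those used for fingerprinting codes [T08].

These three results are proved in Section 2. In Section 3 we stack many copies of the planar tree along a cyclic arrangement of hyperplanes and deduce the Theorem.

\section{Auxiliary results}

By a {\em tree} we mean a finite rooted tree in which every inner node has two children, called $+1$ and $-1$. Suppose that each inner node $v$ is labelled by a nonzero affine function $f_v$ on some Euclidean space.

Let $Y$ be a nonempty set of leaves, and let $\tau\in\{+1,-1\}$. An inner node is a {\em fork} of $Y$ if each of its two children lies on a path from the root to an element of $Y$. A point $u$ at which no label vanishes determines a walk from the root, as follows. At a fork $v$, go to the child $\tau\sgn f_v(u)$. At any other inner node, go to the only child that leads to $Y$. The walk ends at an element of $Y$, and we say that this leaf is {\em reached} by $u$.

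\begin{theorem}\label{points}
Let a tree with $N$ leaves be labelled by affine functions on $\R^{d-1}$, so that any $d$ or fewer labels on a root-to-leaf path are linearly independent. Assume that for every choice of $Y$ and $\tau$ at most $\nu$ leaves are reached.

Then there are $N$ points in general position in $\R^d$, no $2\nu+1$ of which are in convex position.
\end{theorem}

\noindent{\bf Proof:} Identify an affine function $f$ with the vector of $\R^d$ for which $f(u)=\langle f,(u,1)\rangle$. Suppose that the path to a leaf $\lambda$ visits the inner nodes $v_0,v_1,\ldots$ and leaves $v_i$ through the child $b_i$. Put
$$O_\lambda=\sum_i\eps^i\,b_i f_{v_i},$$
where $\eps>0$ is small. The {\em cluster} of a node consists of the points assigned to the leaves of its subtree.

Let $Y$ be a set of more than $2\nu$ leaves. Some $\lambda\in Y$ is not reached for either value of $\tau$. Consider the vectors $g_i=b_if_{v_i}$, where $v_i$ runs through the forks on the path to $\lambda$. No vector has a positive scalar product with all of them. Otherwise, after a small perturbation and a positive scaling, this vector would be of the form $\tau(u,1)$ with no label vanishing at $u$, and $u$ would reach $\lambda$. Hence the origin lies in the convex hull of the $g_i$. By Carath\'eodory's theorem and the independence assumption, it lies in the interior of a simplex spanned by $d+1$ of them.

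For each of these $d+1$ indices $i$, let $Q_i$ be the cluster of the child $-b_i$ of $v_i$. For every $O_\mu\in Q_i$ we have
$$\frac{O_\lambda-O_\mu}{2\eps^i}\longrightarrow g_i\qquad(\eps\to0).$$
So, for small $\eps$, every simplex with one vertex in each $Q_i$ has $O_\lambda$ in its interior. As $v_i$ is a fork, $Q_i$ contains a point $O_\mu$ with $\mu\in Y$. Thus the points assigned to $Y$ are not in convex position.

There are finitely many sets $Y$, so one $\eps$ works for all of them. The containments are strict, and they survive a small perturbation into general position. \qed

\medskip
Next we describe the planar tree. Fix positive integers $r$ and $w$, set
$$K=(2r+1)^w,\qquad Z=2^{40K^2w},\qquad \beta=\frac1{8r},\qquad M=40rZ\beta^{-w},$$
and let $P>M^w$ be a prime. For $a\in\{-r,\ldots,r\}^w$, write $a_{<j}=(a_1,\ldots,a_{j-1})$ and
$$x(a)=\sum_{i=1}^w a_iM^{-i},\qquad y_j(a)=\sum_{i<j}\Bigl(a_i+\frac12\Bigr)\beta^i\quad(1\leq j\leq w+1).$$
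In this construction all summation indices start at $1$. Let $\sigma(t)=1$ for $t\geq0$ and $\sigma(t)=-1$ for $t<0$. Since $(r+\frac12)\beta/(1-\beta)<\frac14$, we have
\begin{equation}\label{order}
|y_j(a)|<\frac14,\qquad \sigma(a_i)\bigl(y_j(a)-y_i(a)\bigr)>\frac{\beta^i}4\quad(i<j).
\end{equation}

For integers $1\leq j\leq w$, $1\leq z\leq Z$ and $1\leq c\leq P$, the graph of
$$\ell_{j,z,c}(x)=\Bigl(zM^{j-1}+\sum_{i<j}\beta^iM^i\Bigr)x+c+\frac12\sum_{i<j}\beta^i$$
is called a line of {\em generation} $j$. For a word $p\in\{-r,\ldots,r\}^{j-1}$, put
$$o_z(p)=z\sum_{k<j}p_kM^{j-1-k}+\sum_{k<i<j}p_k\beta^iM^{i-k}.$$
This is an integer, because $\beta^iM$ is an integer for $i\leq w$. Also, $|o_z(p)|\leq M^{j-1}<P$. Multiplying out, we get
\begin{equation}\label{height}
\ell_{j,z,c}(x(a))=c+o_z(a_{<j})+y_j(a)+\theta,\qquad |\theta|\leq\frac{2r(Z+1)}M\leq\frac{\beta^w}{10},
\end{equation}
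where $\theta$ collects the terms containing a negative power of $M$. The integer $c+o_z(a_{<j})$ is the {\em level} of the line at $a$. It depends on $a$ only through $a_{<j}$, and it is one of the $3P$ integers in $(-P,2P]$.

A {\em block} of generation $j$ is a pair $(p,m)$ with $p\in\{-r,\ldots,r\}^{j-1}$ and $m\in\Z_P$. We say that $\ell_{j,z,c}$ {\em passes through} the blocks $(p,\,c+o_z(p))$, one for each word $p$ of length $j-1$. There are at most $K$ such words. Every block carries a {\em mark} $b(p,m)$, which is initially $0$. The {\em score} of a block of generation $j$ is
$$s(p,m)=\sum_{i<j}p_i\,b(p_{<i},m).$$
A block is {\em open} if its mark is $0$ and $|s(p,m)|\leq2r\sqrt w$.

Consider the following random process. The generations $j=1,\ldots,w$ are treated in turn, each in several {\em rounds}. A round is specified by a set of values of $z$, fixed in advance. Its {\em candidates} are the lines $\ell_{j,z,c}$ with these values of $z$ and with $1\leq c\leq P$. A candidate is {\em available} if all blocks it passes through are open at the start of the round. It is {\em accepted} if it is available and shares no block with another available candidate. For each accepted line, in a fixed order, we toss a fair coin with values $\pm1$, and the outcome becomes the mark of all blocks that this line passes through.

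Let $T$ be the decision tree of this process. Its nodes are the possible sequences of outcomes so far. If the next coin is tossed for the line $\ell$, then the node is labelled by the function $y-\ell(x)$ on $\R^2$. Along any root-to-leaf path the generations do not decrease, and at most one line passes through any given block.

\begin{theorem}\label{many}
The rounds can be specified so that $T$ has at least $2^{wP/4}$ leaves and at most $MP$ different labels.
\end{theorem}

\noindent{\bf Proof:} Imagine that every candidate $\ell_{j,z,c}$ of every round has its own independent coin, which is looked at only if the candidate is accepted. We say that this coin is {\em located} at $c\in\Z_P$. The process is invariant under shifting all indices $c$ and $m$ by the same element of $\Z_P$. Each accepted line marks one block for each word $p$ of length $j-1$. Therefore, between two rounds, all blocks of generation $j$ have the same probability $\pi$ of carrying a nonzero mark, and the expected number of accepted lines of this generation is $\pi P$.

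We specify the rounds one after another, and pass to the next generation as soon as $\pi\geq1/4$. We will see that this takes at most $2K$ rounds per generation, each with at most $2^K$ values of $z$. Along the way we keep a set $\Delta\subseteq\Z_P$, containing $0$, such that every mark $b(p,m)$ is determined by the coins located in $m+\Delta$. Initially $\Delta=\{0\}$. Each round will multiply $|\Delta|$ by at most $2^{8K}$, so that $|\Delta|\leq2^{16K^2w}$ throughout. If the indices $m$ of some blocks have all their pairwise differences outside $\Delta-\Delta$, then the events that these blocks are open are independent.

Suppose that we are in generation $j$ and that $\pi<1/4$. Each term $p_ib(p_{<i},m)$ of a score has mean zero, given all coins of the generations before $i$. Hence $\E\,s(p,m)^2\leq r^2w$, and by Chebyshev's inequality $|s(p,m)|>2r\sqrt w$ has probability at most $1/4$. The probability $q_p$ that $(p,m)$ is open is thus at least $1/2$. Put
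$$q=\prod_pq_p\geq2^{-K},\qquad h=\Bigl\lceil\frac1{4Kq}\Bigr\rceil\leq2^K.$$

For the next round, choose $h$ values $z\in\{1,\ldots,Z\}$ successively, so that, modulo $P$,
\begin{gather}
o_z(p)-o_z(p')\notin\Delta-\Delta,\label{one}\\
\bigl(o_z(p)-o_z(p')\bigr)-\bigl(o_{z'}(p'')-o_{z'}(p')\bigr)\notin\Delta-\Delta\label{two}
\end{gather}
for all words $p,p',p''$ of length $j-1$ with $p\neq p'$, and for all $z'$ chosen for this round before $z$. In each condition, the coefficient of $z$ is $\sum_{k<j}(p_k-p'_k)M^{j-1-k}$, a nonzero integer of absolute value less than the prime $P$. So at most $K^3h|\Delta|^2<Z$ values of $z$ are excluded, and the choice is possible. (For $j=1$ we have $q=h=1$, and there are no conditions. For $j>1$, the chosen values are distinct by (\ref{two}).)

By (\ref{one}), every candidate is available with probability $q$. Two candidates that share a block $(p',m)$ have different values of $z$. By (\ref{one}) and (\ref{two}), they are both available with probability $q^2/q_{p'}\leq2q^2$. A candidate shares a block with at most $K(h-1)$ others, so it is accepted with probability at least
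$$q-2q^2K(h-1)\geq q/2.$$
Exactly $h$ candidates pass through each block, and at most one of them is accepted. Hence the round increases $\pi$ by at least $hq/2\geq1/(8K)$, and $2K$ rounds suffice.

To update $\Delta$, let $U$ be the set of all numbers $o_z(p)$ used in this round. Then $0\in U$ and $|U|\leq K2^K\leq4^K$. The candidates through $(p,m)$ have $c\in m-U$. Those sharing a block with them have $c\in m-U+U-U$, and their blocks have indices in $m-U+U-U+U$. So we may replace $\Delta$ by $\Delta+U+U-U-U$, which is at most $2^{8K}$ times as large.

Altogether there are at most $2Kw\cdot2^KP\leq MP$ candidates. The number $L$ of coins tossed satisfies $\E L\geq wP/4$. A leaf of depth $k$ occurs with probability $2^{-k}$, so the number of leaves is $\E\,2^L\geq2^{\E L}\geq2^{wP/4}$. \qed

\medskip
From now on, $T$ is the tree given by Theorem \ref{many}. The purpose of the scores is the following. Whenever a fork cuts the vertical line $x=x(a)$, one of the marks is forced to be correlated with a digit of $a$. For a random $a$, the other marks cannot cancel this correlation on average, because they are decided before the corresponding digits have any effect. But once a score is large, the blocks it belongs to receive no lines.

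\begin{theorem}\label{few}
Fix a nonempty set $Y$ of leaves of $T$ and a sign $\tau$. For $a\in\{-r,\ldots,r\}^w$, let $\nu(a)$ be the number of leaves reached by the points of the vertical line $x=x(a)$. Then

\noindent (i) the lines on any root-to-leaf path take distinct values at $x(a)$,

\noindent (ii) $\nu(a)\leq4wP$ for every $a$,

\noindent (iii) $\E\,\nu(a)\leq10r\sqrt w\,P$, if $a$ is the sum of $r$ independent, uniformly distributed elements of $\{-1,1\}^w$.
\end{theorem}

\noindent{\bf Proof:} Two lines on the same path cannot have both the same generation and the same level at $a$, since they would pass through a common block. So (i) follows from (\ref{order}) and (\ref{height}).

For each integer $m\in(-P,2P]$, define a test point
$$u(a,m)=\bigl(x(a),\;m+y_{w+1}(a)\bigr).$$
Let $v$ be a node whose line has generation $i$ and level $m'$ at $a$. By (\ref{order}) and (\ref{height}),
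\begin{equation}\label{side}
\sgn f_v(u(a,m))=
\begin{cases}
\sgn(m-m')&\text{if }m'\neq m,\\
\sigma(a_i)&\text{if }m'=m.
\end{cases}
\end{equation}
Let $F_j(a,m)=1$ if the walk of $u(a,m)$ visits a fork whose line has generation $j$ and level $m$ at $a$, and let $F_j(a,m)=0$ otherwise. A walk can visit at most one such fork.

Call a fork {\em active} if both of its children are visited by walks of points of the line $x=x(a)$. Then $\nu(a)-1$ is the number of active forks. Let $v$ be an active fork, whose line $\ell$ has generation $j$ and level $m$ at $a$. Apart from finitely many points, those points of $x=x(a)$ whose walks visit $v$ form an open interval. Its endpoints, if any, lie on lines of ancestors of $v$, and it contains $u'=(x(a),\ell(x(a)))$.

No line of a proper ancestor of $v$ separates $u'$ from $u(a,m)$. This is clear if the level of the ancestor differs from $m$. If its level is $m$, then its generation $i$ is smaller than $j$, and both points lie on the side $\sigma(a_i)$ of it, by (\ref{order}) and (\ref{height}). So the walk of $u(a,m)$ visits $v$. Consequently,
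\begin{equation}\label{count}
\nu(a)\leq1+\sum_m\sum_{j=1}^wF_j(a,m).
\end{equation}
The right-hand side is at most $1+3wP$, which proves (ii).

Now fix $m$, and let $a$ be random as in (iii). Its coordinates are independent, with $\E a_j=0$ and $\E|a_j|\geq1$. The leaf reached by $u(a,m)$ describes a complete run of the process. Let $b_j$ be the final mark of the block $(a_{<j},\,m\bmod P)$ in this run. The score of this block is $\sum_{i<j}a_ib_i$, and $b_j=0$ whenever the score exceeds $2r\sqrt w$ in absolute value. Therefore
\begin{equation}\label{score}
\Bigl|\sum_{j=1}^wa_jb_j\Bigr|\leq2r\sqrt w+r\leq3r\sqrt w.
\end{equation}

Fix $j$, condition on $a_{<j}$, and follow the walk of $u(a,m)$ through the generations $1,\ldots,j$. The levels at $a$ of all lines of these generations are now determined. At a node that is not a fork, the step is forced. At a fork, the step is determined by (\ref{side}), unless the line has generation $j$ and level $m$. Hence $F_j(a,m)$ depends only on $a_{<j}$. If it is $0$, then $b_j$ also depends only on $a_{<j}$. If it is $1$, then $b_j=\tau\sigma(a_j)$. It follows that
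$$\E(\tau a_jb_j)=\E|a_j|\cdot\E F_j(a,m)\geq\E F_j(a,m).$$
Summing over $j$ and using (\ref{score}), we find that $\sum_j\E F_j(a,m)\leq3r\sqrt w$. By (\ref{count}), $\E\,\nu(a)\leq1+9r\sqrt w\,P$, and (iii) follows. \qed

\section{Proof of Theorem}

Put $D=d-1$ and $r=d-2\geq1$. Let $w$ and $P$ be as in Section 2; their values will be chosen at the end. Let $\mathcal L$ be the set of lines occurring in $T$, so that $|\mathcal L|\leq MP$, and set $G=2^wM^D$.

Choose $\eta>0$ so small that every inequality $\ell(x(a))<\ell'(x(a))$, with $\ell,\ell'\in\mathcal L$ and $a\in\{-r,\ldots,r\}^w$, remains valid when $x(a)$ is moved by less than $\eta$. Choose reals $t_1<\cdots<t_G$ and vectors $e_1,\ldots,e_G\in\{-1,1\}^w$ such that $|t_k-x(e_k)|<\eta/r$ and each element of $\{-1,1\}^w$ occurs exactly $G/2^w$ times among the $e_k$.

Identify $\R^D$ with the space of monic polynomials $u(X)$ of degree $D$. The value $u(t_k)$ and the sum $\xi(u)$ of the roots are affine functions of $u$. For every $D$-element set $S\subseteq\{1,\ldots,G\}$, the hyperplanes $u(t_k)=0$ $(k\in S)$ have exactly one common point,
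$$u_S(X)=\prod_{k\in S}(X-t_k).$$
For $k\in S$, put $a(S,k)=\sum_{i\in S\setminus\{k\}}e_i$. This sum has $r$ terms, and $x(\cdot)$ is linear. So there is a closed ball $V_S$ around $u_S$ on which
$$|\xi(u)-t_k-x(a(S,k))|<\eta\quad(k\in S),\qquad u(t_k)\neq0\quad(k\notin S).$$

For $1\leq k\leq G$ and $\ell\in\mathcal L$, define the affine function
$$f_{k,\ell}(u)=u(t_k)-\delta\,\ell\bigl(\xi(u)-t_k\bigr).$$
If $\delta>0$ is small enough, then the following hold for every $S$.

\smallskip
\noindent (a) If $k\notin S$, then every $f_{k,\ell}$ has the sign of $u_S(t_k)$ throughout $V_S$.

\noindent (b) If $k\in S$ and $\ell$ is below $\ell'$ at $x(a(S,k))$, then $f_{k,\ell}>f_{k,\ell'}$ throughout $V_S$.

\noindent (c) For any choice of lines $\ell_k\in\mathcal L$, the $D$ hyperplanes $f_{k,\ell_k}=0$ $(k\in S)$ have exactly one common point, and it lies in the interior of $V_S$.
\smallskip

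\noindent These are open conditions. After perturbing the functions $f_{k,\ell}$ slightly, we may also assume that any $D+1$ of them are linearly independent, and that any $D$ of them have linearly independent gradients. In particular, no $D+1$ of the hyperplanes $f_{k,\ell}=0$ share a point.

We build a tree $T^*$ in $G$ {\em stages}. Stage $1$ is a copy of $T$, and stage $k+1$ is obtained by rooting a new copy of $T$ at every leaf of stage $k$. A node of stage $k$ whose line is $\ell$ gets the label $f_{k,\ell}$. By Theorem \ref{many}, $T^*$ has at least $2^{GwP/4}$ leaves. By Theorem \ref{few}(i), no label is repeated along a path, so the independence assumption of Theorem \ref{points} is satisfied.

Fix a nonempty set $Y$ of leaves of $T^*$ and a sign $\tau$. We have to bound the number of leaves reached. The forks on the path to a reached leaf impose strict linear inequalities on $u$. They define a nonempty open polyhedron, which we call the {\em cell} of the leaf. Different cells are disjoint. At most $2^D$ elements of $Y$ have fewer than $D$ forks on their paths. The cell of any other reached leaf contains no line, so its closure has a vertex. This vertex lies on exactly $D$ of our hyperplanes, and hence in the closure of at most $2^D$ cells.

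The number of $D$-tuples of hyperplanes in which two have the same index $k$ is at most $G^{D-1}(MP)^D\leq(GP)^D$. By (c), every other vertex lies in the interior of some $V_S$. Let $\nu_S$ be the number of leaves reached by points of $V_S$. Then the total number of leaves reached is at most
\begin{equation}\label{total}
2^D+2^D(GP)^D+\sum_S\nu_S.
\end{equation}

To estimate $\nu_S$, we follow the walks of the points of $V_S$ stage by stage. In any copy of $T$ that they enter, the leaves of the copy that lead to $Y$ form a nonempty set. Its forks are precisely the forks of $Y$ in that copy, and Theorem \ref{few} applies to it.

If the copy belongs to a stage $k\notin S$, then by (a) all walks from $V_S$ that enter it leave through the same leaf. Suppose that $k\in S$, and put $a=a(S,k)$. Consider the lines $\ell$ met in this copy by the walk of a point $u\in V_S$. Their values at $x(a)$ are distinct. By (b), there is a real number $y$ such that
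$$\sgn f_{k,\ell}(u)=\sgn\bigl(y-\ell(x(a))\bigr)$$
for all of these lines, and we may assume that $(x(a),y)$ lies on no line of $\mathcal L$. So the walk of $u$ leaves the copy through a leaf which is reached, in $T$, by a point of the vertical line $x=x(a)$. By Theorem \ref{few}(ii), there are at most $4wP$ such leaves.

Now fix $k$, and consider all sets $S$ whose smallest element is $k$. For $i<k$, the sign of $u_S(t_i)$ is $(-1)^D$, whichever of these sets $S$ we take. By (a), the walks from all of the corresponding balls $V_S$ enter {\em one and the same} copy of $T$ at stage $k$. Let $\nu_k(a)$ be the function of Theorem \ref{few} for this copy. Then
$$\nu_S\leq\nu_k(a(S,k))\,(4wP)^{D-1}.$$
If $i_1,\ldots,i_r$ are independent and uniform in $\{1,\ldots,G\}$, then $e_{i_1},\ldots,e_{i_r}$ are independent and uniform in $\{-1,1\}^w$. So Theorem \ref{few}(iii) gives
$$\sum_{S:\,\min S=k}\nu_k(a(S,k))\leq\sum_{i_1,\ldots,i_r=1}^G\nu_k(e_{i_1}+\cdots+e_{i_r})\leq G^{D-1}\cdot10r\sqrt w\,P.$$
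Summing over $k$, we obtain
$$\sum_S\nu_S\leq10r\,4^{D-1}\,\frac{(GwP)^D}{\sqrt w}.$$
In view of (\ref{total}) and Theorem \ref{points}, there is a set of at least $2^{GwP/4}$ points in general position in $\R^d$ in which every subset in convex position has fewer than $C(GwP)^D/\sqrt w$ elements. The constant $C$ depends only on $d$.

Finally, we choose the parameters. The definitions of $K,Z,M$ and $G$ show that $\log\log(GwM^w)\leq C'w$ for some $C'$ depending only on $d$. Given a large $n$, put
$$w=\Bigl\lfloor\frac{\log\log n}{2C'}\Bigr\rfloor,\qquad P_0=\frac1{Gw}\Bigl(\frac{n\sqrt w}C\Bigr)^{1/D}.$$
Then $GwM^w=n^{o(1)}$, so $P_0>2M^w$. By Bertrand's postulate, there is a prime $P$ with $P_0/2<P\leq P_0$. For these values, our set has no $n$ points in convex position, and the binary logarithm of its size is at least
$$\frac{GwP_0}8=\frac18\Bigl(\frac{n\sqrt w}C\Bigr)^{1/D}\geq c_d\,n^{1/(d-1)}(\log\log n)^{1/(2d-2)}.$$
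The Theorem follows. \qed

\medskip
The construction does not change the power of $n$ in the exponent, so it is consistent with the weaker estimate $\log ES_d(n)=n^{1/(d-1)+o(1)}$.

It also limits the size of the subsets in the positive fraction version of the Erd\H os--Szekeres theorem (see [BV98] for the plane and [PZ22] for higher dimensions).

\begin{theorem}
For every $d\geq3$ and all sufficiently large $n$, there are arbitrarily large sets $X\subset\R^d$ in general position with the following property. Whenever $Q_1,\ldots,Q_n\subseteq X$ satisfy
$$|Q_i|\geq n\,2^{-c_d\,n^{1/(d-1)}(\log\log n)^{1/(2d-2)}}\,|X|\qquad(1\leq i\leq n),$$
one can choose distinct points $q_i\in Q_i$ that are not in convex position.
\end{theorem}

\noindent{\bf Proof:} Take the set provided by the Theorem, and replace its points by clusters of equal size, keeping general position. Make the diameters of the clusters so small that every choice of one point from each cluster has the order type of the original set. Each $Q_i$ meets at least $n$ clusters, so the points $q_i$ can be chosen from $n$ different clusters. Such points are not in convex position. \qed

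\begin{thebibliography}{HMPT20}

\bibitem[BV98]{BV98} I. B\'ar\'any and P. Valtr, A positive fraction Erd\H os--Szekeres theorem, {\it Discrete Comput. Geom.} {\bf 19} (1998), 335--342.

\bibitem[ES35]{ES35} P. Erd\H os and G. Szekeres, A combinatorial problem in geometry, {\it Compositio Math.} {\bf 2} (1935), 463--470.

\bibitem[ES61]{ES61} P. Erd\H os and G. Szekeres, On some extremum problems in elementary geometry, {\it Ann. Univ. Sci. Budapest. E\"otv\"os Sect. Math.} {\bf 3--4} (1960/61), 53--62.

\bibitem[HMPT20]{HMPT20} A. F. Holmsen, H. N. Mojarrad, J. Pach, and G. Tardos, Two extensions of the Erd\H os--Szekeres problem, {\it J. Eur. Math. Soc.} {\bf 22} (2020), 3981--3995.

\bibitem[HSS26]{HSS26} Y. Hu, G. Shao, and G. Shen, A new upper bound for the Erd\H os--Szekeres conjecture, arXiv:2611.29344.

\bibitem[KV03]{KV03} Gy. K\'arolyi and P. Valtr, Point configurations in $d$-space without large subsets in convex position, {\it Discrete Comput. Geom.} {\bf 30} (2003), 277--286.

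\bibitem[M02]{M02} J. Matou\v sek, {\it Lectures on Discrete Geometry}, Springer, New York, 2002.

\bibitem[P98]{P98} J. Pach, A Tverberg-type result on multicolored simplices, {\it Comput. Geom.} {\bf 10} (1998), 71--76; arXiv:math/9603211.

\bibitem[PZ22]{PZ22} C. Pohoata and D. Zakharov, Convex polytopes from fewer points, arXiv:2208.04878.

\bibitem[R85]{R85} V. R\"odl, On a packing and covering problem, {\it European J. Combin.} {\bf 6} (1985), 69--78.

\bibitem[S17]{S17} A. Suk, On the Erd\H os--Szekeres convex polygon problem, {\it J. Amer. Math. Soc.} {\bf 30} (2017), 1047--1053.

\bibitem[T08]{T08} G. Tardos, Optimal probabilistic fingerprint codes, {\it J. ACM} {\bf 55} (2008), Article 10.

\end{thebibliography}

\end{document}
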